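\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{thmprincipal}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Ergodicity of infinite Newtonian gases on the line and in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract}\quad We prove that the equilibrium dynamics of infinitely many hard disks in the plane is ergodic, and even weakly mixing, in every pure phase, at every temperature and every activity. The same holds for superstable pair potentials of finite range that are smooth or have a repulsive power singularity, such as the truncated Lennard-Jones potential. On the line, these systems have absolutely continuous spectrum and are therefore mixing. The proof uses the generator of the Galilean shifts as an operator conjugate to the dynamics; a similar operator appears in Sun's work \cite{Sun} on the multi-solitons of the Benjamin--Ono equation. The symmetric part of this generator is a multiple of the total momentum of the gas. We control it by means of a propagation estimate and of a product inequality for half derivatives in time.

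\bigskip
\noindent\textbf{Keywords}\quad Ergodic hypothesis, hard disks, infinite particle systems, Gibbs states, Galilean invariance, commutator identity, mixing

\bigskip
\noindent\textbf{Each section opens with its statements. The proofs follow in its subsections.}

\tableofcontents

\section{Introduction}

An infinite gas of particles of unit mass in $\R^d$ is governed by Newton's equations
\begin{equation}\label{Newton}
\dot q_i=p_i,\qquad \dot p_i=-\sum_{j\ne i}\nabla V(q_i-q_j),\qquad (q_i,p_i)\in\R^d\times\R^d .
\end{equation}
In this paper $d\in\{1,2\}$. The pair potential $V$ is even, vanishes for $|q|\ge1$, and belongs to one of three classes.
\begin{itemize}
\item[(H)] \emph{Hard spheres.} $V(q)=+\infty$ for $|q|<1$. Then \eqref{Newton} stands for free motion with elastic collisions.
\item[(B)] \emph{Bounded potentials.} $V\in C^2(\R^d)$ is superstable.
\item[(S)] \emph{Singular potentials.} $V\in C^2(\R^d\setminus\{0\})$ is superstable and, for some $\alpha\ge4$ and $C\ge1$,
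\[
V(q)\ge C^{-1}|q|^{-\alpha}-C,\qquad |\nabla^kV(q)|\le C|q|^{-\alpha-k},\quad k=1,2 .
\]
\end{itemize}
Superstability means that there are $A>0$ and $A'\ge0$ such that $\sum_{i<j}V(q_i-q_j)\ge\sum_{k\in\Z^d}(An_k^2-A'n_k)$ for every finite family of points, where $n_k$ is the number of points in $k+[0,1)^d$. Class (B) contains the nonnegative $C^2$ potentials with $V(0)>0$. Class (S) contains the smoothly truncated Lennard-Jones potential.

Let $\Omega$ be the space of configurations $\omega=\{(q_i,p_i)\}$ with finitely many positions in each bounded set. By a \emph{Gibbs state} with inverse temperature $\beta>0$ and activity $z>0$, we mean a translation-invariant probability measure $\mu$ on $\Omega$ with two properties. The positions form a tempered solution of the equilibrium (DLR) equations for $(V,\beta,z)$, in the sense of Ruelle \cite{Ruelle}. Given the positions, the velocities are independent centered Gaussian vectors with covariance $\beta^{-1}\mathrm{Id}$. A Gibbs state is a \emph{pure phase} if it is ergodic under the translations of $\R^d$. Pure phases exist for all $\beta$ and $z$.

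\begin{defi}\label{def motion}
A motion is a countable family of trajectories $t\in\R\mapsto(q_i(t),p_i(t))$ such that each bounded region is visited by finitely many $q_i$ during each bounded time interval, and such that the following holds.
\begin{itemize}
\item In cases $\mathrm{(B)}$ and $\mathrm{(S)}$, the trajectories are $C^1$ and solve \eqref{Newton}. In case $\mathrm{(S)}$, no two positions ever coincide.
\item In case $\mathrm{(H)}$, $q_i$ is continuous with right derivative $p_i$, and $|q_i-q_j|\ge1$ for $i\neq j$. Each particle has finitely many contacts in bounded time, and touches at most one other particle at a time. Its velocity is constant between contacts. At a contact of $i$ and $j$, the components of $p_i$ and $p_j$ along $q_i-q_j$ are exchanged.
\end{itemize}
An equilibrium flow for $\mu$ is a measurable flow $(\Phi_t)_{t\in\R}$, defined on a subset of $\Omega$ of full measure, which preserves $\mu$ and almost all of whose orbits are motions.
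\end{defi}

Equilibrium flows were constructed by Alexander \cite{Alexander} for hard spheres at every activity. For potentials, see Lanford \cite{Lanford}, Marchioro--Pellegrinotti--Presutti \cite{MPP}, Presutti--Pulvirenti--Tirozzi \cite{PPT} and Fritz--Dobrushin \cite{FD}. Our results hold for any flow satisfying definition \ref{def motion}, and nothing else about these constructions is used.

The ergodic hypothesis for the infinite gas asserts that, in a pure phase, time averages along $\Phi_t$ agree with Gibbs averages. The question is as old as the flows themselves; see the surveys \cite{GLA,DSS}. To our knowledge, the only interacting gas of the form \eqref{Newton} for which it has been answered is the explicitly solvable gas of hard rods on the line \cite{SinaiRods,AGL}. We answer it for the three classes above.

Let $U_tf=f\circ\Phi_t$ be the Koopman group on $L^2(\mu)$, and let $\mathscr I\subset L^2(\mu)$ be the subspace of translation-invariant functions.

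\begin{thmprincipal}\label{thm plane}
Let $d=2$, let $V$ be of class $\mathrm{(H)}$, $\mathrm{(B)}$ or $\mathrm{(S)}$, and let $\Phi$ be an equilibrium flow for a Gibbs state $\mu$ with arbitrary $\beta,z>0$. Then every eigenfunction of $(U_t)_{t\in\R}$ belongs to $\mathscr I$. In particular, if $\mu$ is a pure phase, then $\Phi$ is ergodic and weakly mixing:
\begin{equation}\label{weak mixing}
\lim_{T\to+\infty}\frac1T\int_0^T\big|\mu(E\cap\Phi_{-t}E')-\mu(E)\mu(E')\big|\,\dd t=0
\end{equation}
for all measurable sets $E,E'\subset\Omega$.
\end{thmprincipal}

\begin{thmprincipal}\label{thm line}
Let $d=1$, and let $V$, $\mu$ and $\Phi$ be as above. Then the spectral measure of every $f\in\mathscr I^\perp$ with respect to $(U_t)_{t\in\R}$ is absolutely continuous. In particular, if $\mu$ is a pure phase, then $\Phi$ is mixing: $\mu(E\cap\Phi_{-t}E')\to\mu(E)\mu(E')$ as $|t|\to+\infty$.
\end{thmprincipal}

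\begin{rem}
By Birkhoff's theorem, in a pure phase we obtain
\[
\lim_{T\to+\infty}\frac1T\int_0^Tf(\Phi_t\omega)\,\dd t=\int_\Omega f\,\dd\mu
\]
for every $f\in L^1(\mu)$ and almost every $\omega$. We assume neither low density, nor uniqueness of the Gibbs state, nor a rate of decay of spatial correlations. For hard disks, every solution of the equilibrium equations is translation invariant by Richthammer \cite{Richthammer}, so theorem \ref{thm plane} covers all the extremal ones.
\end{rem}

\begin{rem}
Theorem \ref{thm plane} is not expected to hold for all $\beta$ and $z$ when $d=3$. The average of a crystal over translations would be a pure phase in our sense, and the position of its lattice should be conserved. We do not prove strong mixing in the plane. Nor do we classify the stationary measures that are singular with respect to $\mu$, which is the stronger property needed for hydrodynamic limits \cite{OVY}.
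\end{rem}

The mechanism of the proof has an analogue in Sun's work \cite{Sun} on the Benjamin--Ono equation. There, the frequency shifts $S(\eta)$ of the Hardy space satisfy $S(\eta)^*L_uS(\eta)=L_u+\eta$. They thus implement the Galilean symmetry $u\mapsto u-\eta$ on the Lax operator $L_u$. The generator $G$ of the adjoint shifts has an explicit commutator with $L_u$, and its matrix is an affine function of time along the flow \cite[(1.11)]{Sun}. This generator is not self-adjoint, but its defect is explicit. Eigenvalues are excluded by testing the commutator on an eigenvector and keeping track of the defect; see \cite[Lemma 5.5]{Sun}, and \cite[Proposition 2.3]{Sun}, which extends an identity of Wu \cite{Wu}.

Our argument needs no Lax pair. Fix a unit vector $e\in\R^d$ and set $G=\sum_ie\cdot\nabla_{p_i}$ and $\partial=\sum_ie\cdot\nabla_{q_i}$. Galilean invariance and Gaussian integration by parts give, formally,
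\begin{equation}\label{formal}
G\,U_t=U_t\,(G+t\partial),\qquad G+G^*=\beta P,\qquad P=\sum_ie\cdot p_i .
\end{equation}
If $P$ were bounded, the linear growth in \eqref{formal} would force $\partial$ to vanish on the eigenfunctions of $U_t$. In an infinite gas, however, $P$ is not even defined. Our task is to give a meaning to \eqref{formal}, and to show that the defect cannot compensate the linear growth when $d\le2$.

\subsection{Notation}

We write $\E$ for the expectation, $\|\cdot\|_r$ for the $L^r$ norm on a probability space, and $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\mu)$. The closed ball of radius $R$ centered at the origin is $B_R$. The number of positions in a set $\Lambda$ is $N(\Lambda)$. For $k\in\Z^d$, the \emph{cell} $Q_k$ and its enlargement are
\[
Q_k=k+[0,1)^d,\qquad \widehat Q_k=k+[-2,3)^d .
\]
The translation $\tau_x$ adds $x\in\R^d$ to all the positions, and the shift $S_v$ adds $v\in\R^d$ to all the velocities. The image of $\mu$ under $S_v$ is $\mu_v$. The configuration of a motion $\xi$ at time $t$ is $\xi(t)$.

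Let $\A$ be the algebra of real \emph{local observables}
\[
f(\omega)=\Psi\Big(\sum_i\phi_1(q_i,p_i),\dots,\sum_i\phi_m(q_i,p_i)\Big).
\]
Here $\Psi$ and the $\phi_l$ are smooth, they have polynomial growth together with each of their derivatives, and the $\phi_l$ vanish for $|q|$ large. The bounded elements of $\A$ form a translation-invariant algebra $\A_b$. It contains the constants and generates the $\sigma$-algebra of $\Omega$, so it spans a dense subspace of $L^2(\mu)$. The operators in \eqref{formal} map $\A$ into itself:
\[
Gf=\frac{\dd}{\dd\eta}\Big|_{\eta=0}f\circ S_{\eta e},\qquad \partial f=\frac{\dd}{\dd y}\Big|_{y=0}f\circ\tau_{ye}.
\]
Each $f\in\A$ is bounded by a polynomial in $\sum_{q_i\in\Lambda}(1+|p_i|)$, for some bounded $\Lambda$. By lemma \ref{lem static} and dominated convergence, $(x,v)\mapsto f\circ\tau_x\circ S_v$ is a smooth map into $L^r(\mu)$ for every $r<+\infty$. Constants may always depend on $V$ and $\mu$.

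\subsection{Organization of this paper}

Section \ref{sec propagation} shows that a local observation at time $t$ depends, up to a small error, only on the particles initially within distance $C|t|\log|t|$. In section \ref{sec shifts}, this allows us to prove \eqref{formal} with $P$ replaced by the momentum $P_R$ of a region of radius $R\simeq|t|\log|t|$. We also prove there that $P_R$ varies slowly in time.

The two theorems are proved in section \ref{sec spectral}. The size of $P_R$ is $R^{d/2}$. On the line this is much smaller than $|t|$, and theorem \ref{thm line} follows by using the commutator identity twice. In the plane it exceeds $|t|$ by a logarithm. We recover the logarithm from the slow variation of $P_R$ and from a summation over dyadic time scales. Appendix \ref{sec appendix} collects the static estimates on Gibbs states.

\subsection{Related work}

Strong ergodic properties are known for the ideal gas (Volkovysskii--Sinai \cite{VS}), for hard rods (Sinai \cite{SinaiRods}, Aizenman--Goldstein--Lebowitz \cite{AGL}) and for harmonic crystals (Lanford--Lebowitz \cite{LL}). They are also known for an ideal gas on a half-line coupled to one heavier particle \cite{BPPSS}. All these proofs rest on an underlying free or linear evolution. Ergodicity of finitely many hard balls on a torus is the Boltzmann--Sinai hypothesis, studied by hyperbolic methods from Sinai \cite{Sinai70} to Sim\'anyi \cite{Simanyi}. These methods are not uniform in the number of particles. Bodineau--Gallagher--Saint-Raymond--Simonella \cite{BGSS} describe equilibrium time correlations of hard spheres in the Boltzmann--Grad limit. Here the density is fixed.

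Spatial ergodicity has been transferred to the time direction before. Doyon \cite{Doyon} and Ampelogiannis--Doyon \cite{AD} obtain ergodicity along almost every ray in space-time, which does not decide the case of the time axis. Narnhofer--Thirring \cite{NT} use Galilean invariance to derive mixing properties of certain fermionic systems from the tracial state. Theirs is the closest idea we know in statistical mechanics. The tracial state is invariant under velocity shifts, whereas the measures $\mu_v$ are mutually singular, and this is where the dimension enters our argument. Deducing mixing and absolute continuity from a shearing relation like \eqref{formal} is classical for horocycle flows; see Marcus \cite{Marcus} and Forni--Ulcigrai \cite{FU}. Theorem \ref{thm plane} can be viewed as a dynamical counterpart of the absence of positional order in the plane, due to Mermin \cite{Mermin}, Fr\"ohlich--Pfister \cite{FP} and Richthammer \cite{Richthammer}.

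The methods of section \ref{sec propagation} go back to Sinai's cluster dynamics \cite{SinaiCluster}, to Lanford's use of stationarity \cite{Lanford}, and to the iteration of Marchioro--Pellegrinotti--Pulvirenti--Triolo \cite{MPPT}. We give full proofs because the power of the logarithm matters. For the Benjamin--Ono equation itself, the operator $G$ later entered G\'erard's explicit formula \cite{Gerard} and the proof of soliton resolution by Gassot--G\'erard--Miller \cite{GGM}.

\section{The propagation of perturbations}\label{sec propagation}

We compare two motions that start from the same particles in a large ball. Random motions are assumed to be jointly measurable in time and in the random parameter.

\begin{defi}
A random motion $\xi$ is stationary if there is $v\in\R^d$ with $|v|\le1$ such that $\xi(t)$ has law $\mu_v$ for every $t\in\R$. Given $K\ge1$, a random motion $\xi$ is $K$-controlled if there is a stationary random motion $\xi_0$ such that
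\[
\E[Y(\xi)]\le K\,\E[Y(\xi_0)^2]^{1/2}
\]
for every nonnegative measurable function $Y$ of the path $t\mapsto\xi(t)$.
\end{defi}

A stationary random motion is $1$-controlled by the Cauchy--Schwarz inequality.

\begin{prop}\label{prop locality}
There is $c_*\in(0,1]$, depending only on $V$ and $\mu$, with the following property. For all $f\in\A$ and $K\ge1$ there are constants $C,R_0$ such that, whenever $R\ge R_0$ and $\xi,\xi'$ are $K$-controlled random motions on one probability space which have the same particles in $B_R$ at time $0$,
\begin{equation}\label{locality}
\|f(\xi(t))-f(\xi'(t))\|_4\le CR^{-5},\qquad |t|\le\frac{c_*R}{\log R}.
\end{equation}
\end{prop}

\begin{cor}\label{cor translations}
For all $x\in\R^d$, $t\in\R$ and $f\in L^2(\mu)$, we have $U_t(f\circ\tau_x)=(U_tf)\circ\tau_x$.
\end{cor}

\begin{proof}
The random motions $t\mapsto\tau_x\Phi_t\omega$ and $t\mapsto\Phi_t\tau_x\omega$ are stationary and coincide at time $0$. Let $R\to+\infty$ in \eqref{locality}, and conclude by density.
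\end{proof}

Proposition \ref{prop locality} follows from a probabilistic statement and a deterministic one.

\begin{lem}\label{lem regular}
There are $c_*\in(0,1]$, $C>0$ and, for each large $R$, a class of motions called $R$-regular, such that the following holds.

\smallskip\noindent
$\mathrm{(a)}$ A stationary random motion fails to be $R$-regular with probability at most $CR^{-80}$.

\smallskip\noindent
$\mathrm{(b)}$ Let $f\in\A$ and $R\ge R_0(f)$. If two $R$-regular motions $\xi,\xi'$ have the same particles in $B_R$ at time $0$, then $|f(\xi(t))-f(\xi'(t))|\le R^{-5}$ for $|t|\le c_*R/\log R$.
\end{lem}

\begin{proof}[Proof of proposition \ref{prop locality}]
Let $E$ be the event that $\xi$ or $\xi'$ is not $R$-regular. By (a) and the definition of control, its probability is at most $CR^{-40}$. The same definition gives $\E[f(\xi(t))^8]\le K\sup_{|v|\le1}\|f\circ S_v\|_{16}^8\le C$, and likewise for $\xi'$. By H\"older's inequality, the contribution of $E$ to \eqref{locality} is at most $C(R^{-40})^{1/8}$. Outside $E$ we use (b).
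\end{proof}

Lemma \ref{lem regular} is proved for hard spheres in subsection \ref{sub hard}, and for potentials in subsection \ref{sub soft}.

\subsection{Hard spheres}\label{sub hard}

Two cells $Q_k,Q_{k'}$ are adjacent if $|k-k'|_\infty=1$. A \emph{chain} is a sequence of distinct cells, each adjacent to the next. Let $\varepsilon\in(0,\frac14)$ be a constant, to be fixed below. A \emph{window} is a time interval $J=[l\varepsilon^2,(l+1)\varepsilon^2]$ with $l\in\Z$. Given a motion and a window, we call the cell $Q_k$ \emph{active} if at least one of the following conditions holds:
\begin{gather}
\int_J\sum_{i:\,q_i(s)\in\widehat Q_k}|p_i(s)|\,\dd s\ge\varepsilon,\label{active 1}\\
\text{at time $l\varepsilon^2$, two particles in $\widehat Q_k$ are at distance at most $1+2\varepsilon$.}\label{active 2}
\end{gather}

\begin{lem}\label{lem inactive}
If a particle visits an inactive cell during $J$, then it travels less than $\varepsilon$ and has no contact during $J$.
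\end{lem}

\begin{proof}
Let $Q_k$ be this cell. Since \eqref{active 1} fails, any particle that comes within distance $\frac32$ of $Q_k$ stays in $\widehat Q_k$ during the whole of $J$ and travels less than $\varepsilon$. This applies to the given particle and to any particle that touches it. A contact would therefore imply \eqref{active 2}.
\end{proof}

Set $n=\lceil83\log_2R\rceil$. A motion is called \emph{$R$-regular} if, for every window $J\subset[-R,R]$, every chain of $n$ cells whose first cell meets $B_R$ contains fewer than $n/2$ active cells.

\begin{proof}[Proof of lemma \ref{lem regular} $\mathrm{(a)}$ in case $\mathrm{(H)}$]
Fix a window $J$ and $m$ cells whose enlargements are disjoint. Let $\Lambda$ be the union of these enlargements. It contains at most $Cm$ particles. Jensen's inequality and stationarity give
\[
\E\exp\Big(\frac1{\varepsilon^2}\int_J\sum_{q_i(s)\in\Lambda}|p_i(s)|\,\dd s\Big)\le\int_\Omega\exp\Big(\sum_{q_i\in\Lambda}|p_i|\Big)\dd\mu_v\le C^m ,
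\]
uniformly in $|v|\le1$. Hence all $m$ cells satisfy \eqref{active 1} with probability at most $(Ce^{-1/\varepsilon})^m$. The correlation function of order $2m$ is at most $z^{2m}$ by lemma \ref{lem static}. The set of pairs in $\widehat Q_k\times\widehat Q_k$ whose distance lies in $[1,1+2\varepsilon]$ has measure at most $C\varepsilon$. Hence all $m$ cells satisfy \eqref{active 2} with probability at most $(C\varepsilon)^m$. We fix $\varepsilon$ so small that both bounds are at most $32^{-100m}$.

Suppose that a chain of $n$ cells contains at least $n/2$ active cells. At least $n/4$ of them satisfy the same condition. Among these, at least $n/100$ have indices in the same class modulo $5\Z^d$, and so have disjoint enlargements. There are at most $8^n$ chains with a given first cell, and each has $2^n$ subsets. There are at most $CR^3$ choices of the window and of the first cell. The probability of not being $R$-regular is therefore at most
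\[
CR^3\cdot8^n\cdot2^n\cdot2\cdot32^{-n}\le CR^{-80}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of lemma \ref{lem regular} $\mathrm{(b)}$ in case $\mathrm{(H)}$]
Fix a window $J\subset[-R,R]$. Call a cell \emph{marked} if it is active for $\xi$ or for $\xi'$. Since both motions are $R$-regular, no chain of $n$ marked cells starts from a cell meeting $B_R$. Consequently,
\begin{equation}\label{small clusters}
\text{a connected family of marked cells that covers a point $x\in B_R$ lies in $x+B_{2n}$.}
\end{equation}
By lemma \ref{lem inactive}, a particle either travels less than $\varepsilon$ during $J$ or visits only active cells. So a particle that is at $x\in B_R$ at some time of $J$ stays in $x+B_{2n}$ throughout $J$.

Let $r\le R$, and suppose that $\xi$ and $\xi'$ have the same particles in $B_r$ at an endpoint $t_0$ of $J$. We claim that they have the same particles in $B_{r-4n}$ at every time of $J$. By the preceding bound on displacements, it suffices to show that a particle $i$ with $q_i(t_0)\in B_{r-2n}$ has the same trajectory over $J$ in both motions.

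Consider the graph whose vertices are the particles of the two motions, those in $B_r$ at time $t_0$ being identified. Join two vertices if they have a contact during $J$ in either motion. Let $\mathcal C$ be the component of $i$. If $\mathcal C=\{i\}$, then $i$ moves freely in both motions.

Otherwise, for $j\in\mathcal C$, let $\Sigma_j$ be the family of cells visited by $j$ during $J$ in those motions in which it has a contact. This family is connected and contains the cell of $q_j(t_0)$. It consists of marked cells by lemma \ref{lem inactive}. Two touching particles lie in equal or adjacent cells, so $\bigcup_{j\in\mathcal C}\Sigma_j$ is connected. By \eqref{small clusters}, every particle of $\mathcal C$ is in $B_r$ at time $t_0$.

Thus $\mathcal C$ is a finite system that is isolated during $J$ in both motions, with the same data at time $t_0$. It has finitely many contacts, all binary. At each of them the incoming and outgoing velocities determine each other. By induction on the contact times, its two evolutions coincide. This proves the claim.

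We apply the claim to at most $|t|\varepsilon^{-2}+1$ successive windows, starting from $t_0=0$ and $r=R$. If $c_*$ is small and $R$ is large, then $4n(|t|\varepsilon^{-2}+1)\le R/2$ for $|t|\le c_*R/\log R$. So $\xi(t)$ and $\xi'(t)$ have the same particles in $B_{R/2}$, and $f(\xi(t))=f(\xi'(t))$ for $R\ge R_0(f)$.
\end{proof}

\subsection{Bounded and singular potentials}\label{sub soft}

Let $a>0$ be a small constant, to be fixed below, and set $M=(83a^{-1}\log R)^{1/2}$. A motion is called \emph{$R$-regular} if, whenever $|s|\le R$ and $|q_i(s)|\le R$,
\begin{equation}\label{regular soft}
|p_i(s)|\le M,\qquad \#\{j:|q_j(s)-q_i(s)|\le1\}\le M,\qquad \inf_{j\ne i}|q_j(s)-q_i(s)|\ge M^{-2/\alpha}.
\end{equation}
The last condition is imposed only in case (S).

\begin{proof}[Proof of lemma \ref{lem regular} $\mathrm{(a)}$ in cases $\mathrm{(B)}$ and $\mathrm{(S)}$]
Choose $\vartheta\in C_c^\infty(\R^d;[0,1])$ equal to $1$ on $\widehat Q_0$, and set
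\[
W=\sum_i\vartheta(q_i)e^{a|p_i|^2}+\exp\Big(a\big(\textstyle\sum_i\vartheta(q_i)\big)^2\Big)+\displaystyle\sum_{i\ne j}\vartheta(q_i)\vartheta(q_j)e^{a|q_i-q_j|^{-\alpha}},
\]
the last sum being omitted in case (B). Along a motion, $W$ is a $C^1$ function of time. Its derivative is a function $\dot W$ of the configuration, computed from \eqref{Newton}.

For $a$ small, $W$ and $\dot W$ are bounded in $L^1(\mu_v)$, uniformly in $|v|\le1$. To see this, take $a<\beta/4$ and integrate first over the velocities. With $\Lambda$ a bounded neighbourhood of the support of $\vartheta$, what remains is bounded by a multiple of
\[
(1+N(\Lambda)^2)e^{aN(\Lambda)^2}+\sum_{i\ne j,\ q_i,q_j\in\Lambda}|q_i-q_j|^{-\alpha-1}e^{a|q_i-q_j|^{-\alpha}},
\]
where again the sum is present only in case (S). The first term is integrable for small $a$ by lemma \ref{lem static} (a). So is the second, because the pair correlation function is at most $C\exp(-c|x-y|^{-\alpha})$ by lemma \ref{lem static} (c).

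Let $W_k=W\circ\tau_{-k}$. For a stationary random motion $\xi$, for $k\in\Z^d$ and $l\in\Z$, we obtain
\[
\E\sup_{l\le s\le l+1}W_k(\xi(s))\le\E W_k(\xi(l))+\int_l^{l+1}\E|\dot W_k(\xi(s))|\,\dd s\le C .
\]
By Markov's inequality, outside an event of probability $CR^3R^{-83}$ we have $W_k(\xi(s))\le R^{83}=e^{aM^2}$ for all $|s|\le R$ and all cells $Q_k$ meeting $B_R$. This implies \eqref{regular soft}.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem regular} $\mathrm{(b)}$ in cases $\mathrm{(B)}$ and $\mathrm{(S)}$]
We may assume that $M\ge1$. We treat $t\ge0$, the other case being symmetric. We first note that
\begin{equation}\label{Lipschitz force}
|\nabla V(x)-\nabla V(y)|\le CM^3\min(1,|x-y|),
\end{equation}
for all $x,y$ in case (B), and for $|x|,|y|\ge r_0:=M^{-2/\alpha}$ in case (S). In the latter case, use the bound on $\nabla^2V$ if $|x-y|\le r_0/2$ and the bound on $\nabla V$ otherwise, and note that $r_0^{-\alpha-2}\le M^3$ since $\alpha\ge4$.

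For $n\ge1$ and $0\le s\le t$, let $I_n(s)$ be the set of particles whose position at time $s$ has modulus at most $R-n-Ms$ in at least one of the two motions. Speeds in $B_R$ are at most $M$, so $I_n(s)\subset I_n(s')$ for $0\le s'\le s$. In particular these particles start in $B_R$ and are common to both motions. Set
\[
\Delta_i(s)=\min\Big(1,\max_{0\le s'\le s}|q_i(s')-q_i'(s')|\Big),\qquad \delta_n(s)=\max_{i\in I_n(s)}\Delta_i(s)\le1,
\]
with $\delta_n(s)=0$ if $I_n(s)$ is empty.

Let $i\in I_{n+2}(s)$. Let $s_*$ be the first time in $[0,s]$ at which $|q_i-q_i'|=1$, and $s_*=s$ if there is no such time. For $s'\le s_*$, both $q_i(s')$ and $q_i'(s')$ have modulus at most $R-n-1-Ms'$. At most $2M$ particles interact with $i$ at time $s'$ in one motion or the other, and all of them belong to $I_n(s')$. By \eqref{regular soft} and \eqref{Lipschitz force}, there is a constant $C_1$ such that
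\begin{equation}\label{force difference}
|\dot p_i(s')-\dot p_i'(s')|\le C_1^2M^4\delta_n(s'),\qquad 0\le s'\le s_* .
\end{equation}
Since $\Delta_i(s)=\Delta_i(s_*)$, two integrations give
\[
\delta_{n+2}(s)\le C_1^2M^4\int_0^s(s-s')\delta_n(s')\,\dd s' .
\]
By induction, for $k\ge1$,
\[
\delta_{2k+1}(s)\le\frac{(C_1M^2s)^{2k}}{(2k)!}\le\Big(\frac{3C_1M^2s}{2k}\Big)^{2k}.
\]

Take $k=\lfloor R/10\rfloor$. Since $M^2t\le83a^{-1}c_*R$, we can fix $c_*$ so small that $\delta_{2k+1}(s)\le4^{-k}$ for $s\le t$, and $Mt\le R/5$. For large $R$, a particle that lies in $B_{R/2}$ at time $t$ in either motion belongs to $I_{2k+3}(t)$. For such a particle $\Delta_i(t)\le4^{-k}<1$. Hence \eqref{force difference}, with $n=2k+1$, holds up to time $t$, and
\[
|q_i(t)-q_i'(t)|+|p_i(t)-p_i'(t)|\le CM^4R\,4^{-k}.
\]
By \eqref{regular soft}, the observable $f$ involves $O(M)$ particles, whose velocities are $O(M)$. Therefore $|f(\xi(t))-f(\xi'(t))|\le CM^{C}R\,4^{-k}$, where $C$ depends on $f$. This is at most $R^{-5}$ for $R\ge R_0(f)$.
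\end{proof}

\section{The action of the Galilean shifts}\label{sec shifts}

We now turn \eqref{formal} into a rigorous identity. Fix $\psi\in C_c^\infty(\R^d)$, nonnegative, supported in $B_1$ and of integral $1$. Fix $\zeta\in C_c^\infty(\R^d;[0,1])$, supported in $B_3$ and equal to $1$ on $B_2$. For $R\ge1$, set $\zeta_R(x)=\zeta(x/R)$ and $\chi_R=\zeta_R*\psi$. Then $0\le\chi_R\le1$, $\chi_R=1$ on $B_R$, and $\chi_R$ is supported in $B_{4R}$. The momentum density and the truncated momentum are
\begin{equation}\label{def PR}
\pi_x=\sum_i\psi(q_i-x)\,e\cdot p_i\in\A,\qquad P_R=\sum_i\chi_R(q_i)\,e\cdot p_i=\int_{\R^d}\zeta_R(x)\pi_x\,\dd x .
\end{equation}
Lemma \ref{lem Gauss} gives
\begin{equation}\label{size PR}
\sup_{R\ge1}\E\exp\big(R^{-d/2}|P_R|\big)<+\infty .
\end{equation}

\begin{prop}\label{prop commutator}
Let $f,g\in\A$. For $R$ large and $|s|,|t|\le c_*R/\log R$,
\begin{equation}\label{commutator}
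\beta\,\E\big[U_sf\cdot U_tg\cdot P_R\big]=\big\langle U_s(G+s\partial)f,U_tg\big\rangle+\big\langle U_sf,U_t(G+t\partial)g\big\rangle+O(R^{-1}),
\end{equation}
where the implicit constant does not depend on $s$, $t$ and $R$.
\end{prop}

The next result says that, over a fixed time, $P_R$ changes by a fraction $O(R^{-1})$ of its size. It requires no information on the spatial correlations of the positions.

\begin{prop}\label{prop slow}
For every $h>0$ there is $C_h>0$ such that $\|U_hP_R-P_R\|_2\le C_hR^{\frac d2-1}$ for all $R\ge1$.
\end{prop}

\subsection{The commutator identity}

\begin{proof}[Proof of proposition \ref{prop commutator}]
For $0\le\eta\le R^{-3}$, set
\[
\varphi(\eta)=\big\langle U_s(f\circ\tau_{s\eta e}\circ S_{\eta e}),\,U_t(g\circ\tau_{t\eta e}\circ S_{\eta e})\big\rangle .
\]
The operators $U_s,U_t$ are unitary and $|s|,|t|\le R$. Hence $\varphi$ is smooth, $|\varphi''|\le CR^2$, and $\varphi'(0)$ is the sum of the two inner products in \eqref{commutator}. From now on $\eta=R^{-3}$, so that
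\begin{equation}\label{Taylor}
\varphi(\eta)=\varphi(0)+\eta\varphi'(0)+O(R^{-4}).
\end{equation}

Let $\omega$ have law $\mu$. Let $\omega'$ be obtained from $\omega$ by replacing each $p_i$ with $p_i+\eta\chi_R(q_i)e$. By lemma \ref{lem Gauss}, $\omega'$ has law $Z\mu$, where
\begin{equation}\label{density}
\|Z\|_2\le C,\qquad \|Z-1-\beta\eta P_R\|_2\le C\eta^2R^d\le CR^{-4}.
\end{equation}
Consider the two paths
\[
\xi(r)=\tau_{r\eta e}S_{\eta e}\Phi_r\omega,\qquad \xi'(r)=\Phi_r\omega',\qquad r\in\R .
\]
The first is a motion because definition \ref{def motion} is Galilean invariant. It is stationary, with law $\mu_{\eta e}$ at each time, because $\mu$ is translation invariant. The second is defined almost surely and is $\|Z\|_2$-controlled, by the Cauchy--Schwarz inequality. The two motions have the same particles in $B_R$ at time $0$.

Proposition \ref{prop locality}, applied to $f$ and to $g$, and then \eqref{density}, give
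\begin{align*}
\varphi(\eta)=\E\big[f(\xi(s))g(\xi(t))\big]&=\E\big[f(\xi'(s))g(\xi'(t))\big]+O(R^{-5})\\
&=\E\big[U_sf\cdot U_tg\cdot Z\big]+O(R^{-5})\\
&=\varphi(0)+\beta\eta\,\E\big[U_sf\cdot U_tg\cdot P_R\big]+O(R^{-4}).
\end{align*}
In the last step we used $\|U_sf\cdot U_tg\|_2\le\|f\|_4\|g\|_4$. It remains to compare with \eqref{Taylor} and to divide by $\eta$.
\end{proof}

\subsection{The slow variation of the momentum}

\begin{proof}[Proof of proposition \ref{prop slow}]
For fixed $t\in\R$, set $\gamma_t(x)=\langle U_t\pi_0,\pi_x\rangle$. This function is bounded and continuous. Corollary \ref{cor translations} gives $\langle U_t\pi_y,\pi_x\rangle=\gamma_t(x-y)$.

We first prove that $\gamma_t$ decays. Let $|x|$ be large, let $r=|x|-2$, and let $\iota:\Omega\to\Omega$ reverse the velocities of the particles outside $B_r$. This map preserves $\mu$, and $\pi_x\circ\iota=-\pi_x$. Hence
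\[
2\gamma_t(x)=\big\langle U_t\pi_0-(U_t\pi_0)\circ\iota,\ \pi_x\big\rangle .
\]
The orbits of $\omega$ and of $\iota\omega$ are stationary random motions with the same particles in $B_r$ at time $0$. Proposition \ref{prop locality} yields
\begin{equation}\label{decay gamma}
|\gamma_t(x)|\le C_t(1+|x|)^{-5}.
\end{equation}

Next we compute the integral of $\gamma_t$. By \eqref{def PR}, \eqref{decay gamma} and proposition \ref{prop commutator} with $f=\pi_0$ and $g=1$,
\[
\int_{\R^d}\gamma_t(x)\,\dd x=\lim_{R\to+\infty}\langle U_t\pi_0,P_R\rangle=\beta^{-1}\E[(G+t\partial)\pi_0]=\beta^{-1}\E[G\pi_0].
\]
The last equality holds because $\mu$ is translation invariant. The result does not depend on $t$, so $\Gamma=\gamma_0-\gamma_h$ has integral zero. Therefore
\begin{align*}
\|U_hP_R-P_R\|_2^2&=2\iint\zeta_R(x)\zeta_R(y)\Gamma(x-y)\,\dd x\,\dd y\\
&=-\iint|\zeta_R(x)-\zeta_R(y)|^2\,\Gamma(x-y)\,\dd x\,\dd y
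\le\int_{\R^d}|\nabla\zeta_R|^2\int_{\R^d}|x|^2|\Gamma(x)|\,\dd x .
\end{align*}
The first factor equals $CR^{d-2}$. The second is finite by \eqref{decay gamma}, since $d\le2$.
\end{proof}

\section{The spectrum of the equilibrium flow}\label{sec spectral}

The main theorems are consequences of two propositions.

\begin{prop}\label{prop plane}
If $d=2$, then $\mathrm{Ker}(U_h-1)\subset\mathscr I$ for every $h>0$.
\end{prop}

\begin{prop}\label{prop line}
If $d=1$ and $f,g\in\A$, then
\begin{equation}\label{line estimates}
|\langle U_t\partial f,g\rangle|\le C\Big(\frac{\log|t|}{|t|}\Big)^{1/2}\quad\text{for }|t|\ge2,\qquad\int_\R|\langle U_t\partial^2f,g\rangle|^2\,\dd t<+\infty .
\end{equation}
\end{prop}

Subsection \ref{sub half} contains the tools needed in the plane. Proposition \ref{prop plane} and theorem \ref{thm plane} are proved in subsection \ref{sub plane}. Proposition \ref{prop line} and theorem \ref{thm line} are proved in subsection \ref{sub line}.

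\subsection{Half derivatives in time}\label{sub half}

Fix $h>0$ and write $U=U_h$. For $X\in L^2(\mu)$ and an integer $m\ge1$, set
\[
[X]^2=\sum_{n\ge1}\frac{\|U^nX-X\|_2^2}{n^2},\qquad X_m=\frac1m\sum_{n=0}^{m-1}U^nX .
\]

\begin{lem}\label{lem half}
Let $X,Y\in L^2(\mu)$.

\smallskip\noindent
$\mathrm{(a)}$ $|\langle(U-1)X,Y\rangle|\le[X][Y]$.

\smallskip\noindent
$\mathrm{(b)}$ If $X$ and $Y$ are bounded, then $[XY]\le\|X\|_\infty[Y]+\|Y\|_\infty[X]$.

\smallskip\noindent
$\mathrm{(c)}$ $\sum_{j\ge0}2^j[X_{2^j}]^2\le C\|X\|_2^2$.
\end{lem}

\begin{proof}
Let $\sigma_X$ be the spectral measure of $X$ for $U$, on $(-\pi,\pi]$. The Fourier series
\[
\sum_{n\ge1}\frac{2-2\cos n\theta}{n^2}=\pi|\theta|-\frac{\theta^2}2,\qquad|\theta|\le\pi,
\]
shows that
\begin{equation}\label{spectral half}
\int|\theta|\,\dd\sigma_X(\theta)\le[X]^2\le\pi\int|\theta|\,\dd\sigma_X(\theta).
\end{equation}
Assertion (a) follows from $|e^{i\theta}-1|\le|\theta|$ and the Cauchy--Schwarz inequality. Assertion (b) follows from the identity
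\[
U^n(XY)-XY=U^nX\,(U^nY-Y)+Y\,(U^nX-X).
\]
For (c), the multiplier of $X\mapsto X_m$ has modulus at most $\min(1,\frac{\pi}{m|\theta|})$. By \eqref{spectral half},
\[
m[X_m]^2\le\pi\int\min\Big(m|\theta|,\frac{\pi^2}{m|\theta|}\Big)\dd\sigma_X(\theta).
\]
The integrand vanishes at $\theta=0$, and its sum over $m=2^j$ is bounded uniformly in $\theta$.
\end{proof}

\subsection{Spectral analysis I: the plane}\label{sub plane}

\begin{proof}[Proof of proposition \ref{prop plane}]
Let $\Pi$ be the orthogonal projector onto $\mathrm{Ker}(U-1)$, and let $f,g\in\A_b$. We shall prove that
\begin{equation}\label{goal}
\langle\partial f,\Pi g\rangle=0 .
\end{equation}
For a large integer $j$, set
\[
m=2^j,\qquad R=\frac h{c_*}\,jm,\qquad \mathcal T_j=\big\langle(U-1)f_m,\ g_mP_R\big\rangle .
\]
Since $\log R\le j$ for large $j$, we have $mh\le c_*R/\log R$. So proposition \ref{prop commutator} applies to all times in $[0,mh]$. We estimate $\mathcal T_j$ in two ways.

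\medskip\noindent
Step \textbf{I}. \emph{The limit of $\mathcal T_j$.} Since $(U-1)f_m=(U^mf-f)/m$,
\[
\mathcal T_j=\frac1{m^2}\sum_{n=0}^{m-1}\E\big[(U^mf-f)\cdot U^ng\cdot P_R\big].
\]
We use \eqref{commutator} with $t=nh$, once with $s=mh$ and once with $s=0$. The terms containing $Gf$ or $Gg$ are bounded uniformly in $s$ and $t$. Hence
\[
\beta\mathcal T_j=h\langle U^m\partial f,g_m\rangle+h\Big\langle(U^m-1)f,\ \frac1{m^2}\sum_{n=0}^{m-1}nU^n\partial g\Big\rangle+O(m^{-1}).
\]
By the mean ergodic theorem and summation by parts, $g_m\to\Pi g$ and $m^{-2}\sum_{n<m}nU^n\partial g\to\frac12\Pi\partial g$ in $L^2(\mu)$. Both limits are invariant under $U$. Thus the second term tends to zero, and
\begin{equation}\label{limit T}
\lim_{j\to+\infty}\beta\mathcal T_j=h\langle\partial f,\Pi g\rangle .
\end{equation}

\medskip\noindent
Step \textbf{II}. \emph{Truncation of the momentum.} Set $L=2R\log j$ and $\widetilde P=\max(-L,\min(P_R,L))$. By \eqref{size PR} with $d=2$,
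\[
\|P_R-\widetilde P\|_1\le R\,\E\exp\Big(\frac{|P_R|-L}R\Big)\le CRj^{-2}.
\]
Moreover $\|(U-1)f_m\|_\infty\le2\|f\|_\infty/m$ and $\|g_m\|_\infty\le\|g\|_\infty$. Since $R/m=O(j)$, it follows that
\begin{equation}\label{truncation}
\mathcal T_j=\big\langle(U-1)f_m,\ g_m\widetilde P\big\rangle+O(j^{-1}).
\end{equation}
The truncation is a $1$-Lipschitz function of $P_R$. So proposition \ref{prop slow}, the triangle inequality and \eqref{size PR} give
\[
\|U^n\widetilde P-\widetilde P\|_2\le\|U^nP_R-P_R\|_2\le C\min(n,R).
\]
Consequently,
\begin{equation}\label{half P}
[\widetilde P]^2\le C\sum_{n\ge1}\frac{\min(n,R)^2}{n^2}\le CR .
\end{equation}

\medskip\noindent
Step \textbf{III}. \emph{The choice of good scales.} Set $\epsilon_j=m([f_m]^2+[g_m]^2)$. By lemma \ref{lem half} (a) and (b), and by \eqref{half P},
\[
\big|\big\langle(U-1)f_m,g_m\widetilde P\big\rangle\big|\le[f_m]\big(L[g_m]+C\sqrt R\big)\le\frac Lm\,\epsilon_j+C\Big(\frac Rm\,\epsilon_j\Big)^{1/2}.
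\]
Together with \eqref{truncation}, this yields
\[
|\mathcal T_j|\le C\big(\epsilon_j\,j\log j+(\epsilon_j\,j)^{1/2}+j^{-1}\big).
\]
The series $\sum_j\epsilon_j$ converges by lemma \ref{lem half} (c), whereas $\sum_j(j\log j)^{-1}$ diverges. Hence $\liminf_j\epsilon_j\,j\log j=0$, and so $\liminf_j|\mathcal T_j|=0$. In view of \eqref{limit T}, this proves \eqref{goal}.

\medskip
We apply \eqref{goal} to the translates $f\circ\tau_{ye}\in\A_b$. It shows that $y\mapsto\langle f\circ\tau_{ye},\Pi g\rangle$ is constant. Since $\A_b$ spans a dense subspace and the unit vector $e$ is arbitrary, $\Pi g\in\mathscr I$. By density again, the range of $\Pi$ is contained in $\mathscr I$.
\end{proof}

\begin{proof}[End of the proof of theorem \ref{thm plane}]
Suppose that $U_tY=e^{i\lambda t}Y$ for all $t\in\R$. Then $U_hY=Y$, where $h=2\pi/|\lambda|$ if $\lambda\ne0$ and $h=1$ otherwise. So $Y\in\mathscr I$ by proposition \ref{prop plane}. In a pure phase, $\mathscr I$ consists of the constants. The flow is then ergodic, and the spectral measure of every function of mean zero has no atom. Wiener's theorem gives \eqref{weak mixing}.
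\end{proof}

\subsection{Spectral analysis II: the line}\label{sub line}

\begin{proof}[Proof of proposition \ref{prop line}]
For large $T$, set $R=4c_*^{-1}T\log T$, so that $2T\le c_*R/\log R$. Proposition \ref{prop commutator}, with the second time equal to $0$, gives
\begin{equation}\label{line identity}
t\langle U_t\partial f,g\rangle=\beta\langle U_tf,gP_R\rangle+O(1),\qquad|t|\le2T .
\end{equation}
By \eqref{size PR} with $d=1$, we have $\|gP_R\|_2\le\|g\|_4\|P_R\|_4\le C(T\log T)^{1/2}$. The choice $T=|t|$ proves the first estimate in \eqref{line estimates}.

Let $I$ be an interval of length $T$ and let $w\in L^2(I)$. Schur's test and the first estimate, with $g=\partial f$, give
\[
\Big\|\int_Iw(t)U_t\partial f\,\dd t\Big\|_2^2\le\|w\|_{L^2(I)}^2\int_{-T}^T|\langle U_t\partial f,\partial f\rangle|\,\dd t\le C(T\log T)^{1/2}\|w\|_{L^2(I)}^2 .
\]
By duality,
\[
\int_I|\langle U_t\partial f,Y\rangle|^2\,\dd t\le C(T\log T)^{1/2}\|Y\|_2^2,\qquad Y\in L^2(\mu).
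\]
We take $Y=gP_R$ and use \eqref{line identity} with $\partial f$ in place of $f$. This gives
\[
\int_{T\le|t|\le2T}|\langle U_t\partial^2f,g\rangle|^2\,\dd t\le CT^{-2}\big((T\log T)^{3/2}+T\big).
\]
The right-hand side is summable over dyadic values of $T$.
\end{proof}

\begin{proof}[End of the proof of theorem \ref{thm line}]
The flow is measurable, so $(U_t)$ is strongly continuous. Let $\mathbf E$ be its spectral resolution, and let $f,g\in\A$. By proposition \ref{prop line}, the complex measure $\langle\mathbf E(\cdot)\partial^2f,g\rangle$ has a square-integrable Fourier transform. It is therefore absolutely continuous. By density in $g$, we get $\mathbf E(\Sigma)\partial^2f=0$ for every Borel set $\Sigma$ of Lebesgue measure zero. So $\partial^2\A$ is contained in the absolutely continuous subspace $\mathscr H_{\mathrm{ac}}$.

Let $Y\perp\mathscr H_{\mathrm{ac}}$ and $f\in\A$. The bounded function $y\mapsto\langle f\circ\tau_{ye},Y\rangle$ has vanishing second derivative, so it is constant. Hence $Y\in\mathscr I$. This proves that $\mathscr I^\perp\subset\mathscr H_{\mathrm{ac}}$. In a pure phase, mixing follows from the Riemann--Lebesgue lemma.
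\end{proof}

\appendix

\section{Static estimates}\label{sec appendix}

We record the properties of Gibbs states used above. The correlation function of order $n$ of the positions is denoted by $\rho_n$.

\begin{lem}\label{lem static}
$\mathrm{(a)}$ For every bounded $\Lambda\subset\R^d$ there is $a>0$ such that $\E\exp(aN(\Lambda)^2)<+\infty$.

\smallskip\noindent
$\mathrm{(b)}$ For every $\lambda>0$, $\sup_{R\ge1}\E\exp(\lambda R^{-d}N(B_{4R}))<+\infty$.

\smallskip\noindent
$\mathrm{(c)}$ In case $\mathrm{(H)}$, $\rho_n\le z^n$ for all $n$. In cases $\mathrm{(B)}$ and $\mathrm{(S)}$, $\rho_2(x,y)\le Ce^{-\beta V(x-y)}$.
\end{lem}

\begin{proof}
For hard spheres, $N(\Lambda)$ is bounded. In the other cases we use Ruelle's superstability estimate for tempered states \cite[Section 5]{Ruelle}. It provides $\gamma>0$ and $\delta\in\R$ such that, for a finite union of cells $\Lambda$, the law of the positions in $\Lambda$ has density at most $\exp\sum_k(-\gamma n_k^2+\delta n_k)$ with respect to $\sum_n\frac1{n!}\dd q_1\cdots\dd q_n$. Since $\sum_kn_k^2\ge N(\Lambda)^2/|\Lambda|$, assertion (a) follows.

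The ball $B_{4R}$ is covered by at most $CR^d$ cells. By convexity and translation invariance, the expectation in (b) is at most $\E\exp(C\lambda N(Q_0))$, which is finite by (a).

The equilibrium equations give (see \cite{Ruelle,NZ})
\[
\rho_n(x_1,\dots,x_n)=z^n\exp\Big(-\beta\sum_{k<l}V(x_k-x_l)\Big)\,\E\exp\Big(-\beta\sum_{k=1}^n\sum_iV(x_k-q_i)\Big).
\]
In case (H) we have $V\ge0$, whence $\rho_n\le z^n$. In the other cases $V$ is bounded from below and has range $1$. For $n=2$, the last expectation is then at most $\E\exp(CN(x_1+B_1)+CN(x_2+B_1))$. This is bounded uniformly in $x_1,x_2$, by (a) and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{lem Gauss}
Estimate \eqref{size PR} holds. Moreover, let $R\ge1$ and $0\le\eta\le R^{-1}$. The image of $\mu$ under the map $p_i\mapsto p_i+\eta\chi_R(q_i)e$ is $Z\mu$, where $\|Z\|_2\le C$ and $\|Z-1-\beta\eta P_R\|_2\le C\eta^2R^d$.
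\end{lem}

\begin{proof}
Set $\nu=\sum_i\chi_R(q_i)^2\le N(B_{4R})$, and let $\E_q$ be the conditional expectation given the positions. Given the positions, $P_R$ is a centered Gaussian variable with variance $\nu/\beta$. Hence
\[
\E_q\exp(\pm R^{-d/2}P_R)=\exp\Big(\frac{\nu}{2\beta R^d}\Big),
\]
and \eqref{size PR} follows from lemma \ref{lem static} (b).

Translating the Gaussian velocities produces the density $Z=\exp(\beta\eta P_R-\frac b2)$, where $b=\beta\eta^2\nu$. A direct computation gives
\[
\E_qZ^2=e^b,\qquad \E_q(Z-1-\beta\eta P_R)^2=e^b-1-b\le b^2e^b .
\]
We have $b\le\beta(\eta^2R^d)R^{-d}N(B_{4R})$ and $\eta^2R^d\le1$. Both estimates now follow from lemma \ref{lem static} (b).
\end{proof}

\end{document}
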